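\documentclass[11pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pa}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title{Embedded minimal surfaces with an even number of ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every even $r\ge4$ and every $g\ge r-2$ there is a properly embedded minimal surface in $\R^3$ of genus $g$ with $r$ ends. This is the existence part of the Hoffman--Meeks conjecture for all even $r$. The surfaces have two catenoidal ends, $r-2$ planar ends and three planes of symmetry. They are found by minimizing a conformal invariant of polygons, which is controlled by a vortex type Hamiltonian with counter-rotating layers of vortices.
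\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Sigma\subset\R^3$ be a connected, properly embedded minimal surface of finite genus $g$ with $r$ ends, $2\le r<\infty$. By a theorem of Collin \cite{Collin} it has finite total curvature, so its ends are asymptotic to parallel planes or half-catenoids. If $r=2$ or $g=0$ then $\Sigma$ is a catenoid \cite{Schoen,LopezRos}. Hoffman and Meeks conjectured that for $r\ge3$ the pair $(g,r)$ occurs if and only if
\begin{equation}\label{eq:HM}
  g\ge r-2;
\end{equation}
see \cite[Conjecture~1.1]{MPR}. We are concerned with the sufficiency of \eqref{eq:HM}.

For $r=3$ all genera $g\ge1$ are realized by the surfaces of Costa \cite{Costa} and Hoffman--Meeks \cite{HM}. Examples with four ends are due to Wohlgemuth \cite{Wohlgemuth}; see also the survey \cite{HK}. Embedded surfaces with arbitrarily many ends were constructed by Kapouleas \cite{Kapouleas} and Traizet \cite{Traizet:2002,Traizet:2010}. These constructions are perturbative. The first needs a very large genus, and in the others the ordering of the ends forces the genus to grow at least quadratically in $r$. Weber and Wolf \cite{WW} studied surfaces of small genus with an odd number of ends, but showed embeddedness only outside a compact set. In the other direction, Meeks, P\'erez and Ros \cite{MPR} proved that $r$ is bounded in terms of $g$.

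Our result covers the whole range \eqref{eq:HM} when $r$ is even.

\begin{Thm}\label{thm:main}
Let $r\ge4$ be even and let $g\ge r-2$. Then there exists a connected, properly embedded minimal surface $\Sigma\subset\R^3$ of genus $g$ with $r$ ends. It is invariant under the reflections in the three coordinate planes. Its top and bottom ends are catenoidal, the other ends are planar, and all ends are horizontal.
\end{Thm}

\begin{Rem}\label{rem:main}
a) The surface has total curvature $-4\pi(g+r-1)$ and meets the plane $x_3=0$ in $g-r+3$ closed curves. It can be pictured as $r$ horizontal sheets. The two middle sheets are joined by $g-r+3$ necks along the $x_1$-axis, and any other two neighbouring sheets are joined by two necks.

b) We do not settle the conjecture for odd $r\ge5$. Our argument needs a horizontal plane of symmetry, and this forces $r$ to be even. Nor do we address the necessity of \eqref{eq:HM}.

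c) For $r=4$ and $g=2,3$ the surfaces are presumably among those of \cite{Wohlgemuth}. We make no claim about uniqueness.
\end{Rem}

The compactness argument is modelled on the work of Ahmedou, Bartsch and Fiernkranz \cite{ABF} on Hamiltonians $\sum_{i\ne k}\Gamma_i\Gamma_kG(p_i,p_k)+\Psi(p)$ with vorticities of both signs. Two ideas from that paper are used. First, the Hamiltonian is under control when the vortices are confined to different curves. Second, its behaviour under dilations is governed by $\sum_{i\ne k}\Gamma_i\Gamma_k$, so that compactness holds when this number does not vanish; in \cite{ABF} this rests on a lemma of Kuhl \cite{Kuhl}. In our problem the vortices are the necks. Necks of the same layer repel each other and necks of adjacent layers attract each other, as in Traizet's force balance \cite{Traizet:2002}. We confine adjacent layers to perpendicular lines. It turns out that \emph{every} conformal structure in our class admits such a description, so no perturbation argument is needed. The dilation coefficient is then negative for all the topological types in Theorem~\ref{thm:main}; see Lemma~\ref{lem:vortex} and Remark~\ref{rem:vortex}.

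Some other ingredients also have precedents. Fraser and Schoen \cite{FS} produce minimal surfaces by optimizing over conformal structures, and keep the topology because a new boundary component improves the optimum. Karpukhin, Kusner, McGrath and Stern \cite{KKMS} do this in the presence of reflection symmetries. Lemma~\ref{lem:sheets} is a special case of the nets of Eremenko and Gabrielov \cite{EG}. Lemma~\ref{lem:injective} uses the classical fact that a domain with small Gauss image is stable, cf.\ \cite{BdC}.

\section{The extremal problem for Theorem~\ref{thm:main}}\label{sec:problem}

We fix integers $n\ge1$ and $m\ge1$. The surface will have $r=2n+2$ ends and genus $g=2n+m-1$. Its part in the positive octant will be parametrized by the upper half-plane $\Hh$, with coordinate $\zeta$. We identify $\R^2$ with $\C$ and write $Q$ for the closed first quadrant.

A \emph{configuration} consists of real numbers
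\[
  a_n<\dots<a_0<e_0<\dots<e_{n-1}
\]
and a nonempty set $K\subset[a_0,e_0)$ which is a finite union of compact intervals of positive length. We put $e_n=\infty$ and call $e_0,\dots,e_n$ the \emph{ends}. Let $m(K)$ be the number of components of $K\cup(2a_0-K)$; it is odd if and only if $a_0\in K$. We set
\[
  f(\zeta)=\frac{\prod_{j=0}^n(\zeta-a_j)}{\prod_{j=0}^{n-1}(e_j-\zeta)}
\]
and divide the real line into the sets
\[
  B_1=\overline{\{f<0\}},\qquad B_2=\overline{\{f>0\}\setminus K},\qquad B_3=K .
\]
The set $B_i$ will be mapped into the plane $x_i=0$. Let $E_0=(a_0,e_0)$ and $E_j=(e_{j-1},e_j)$ for $1\le j\le n$. Then $E_j\subset B_1$ for odd $j$, and $f>0$ on $E_j$ for even $j$. The points $a_j$, $e_j$ and the endpoints of $K$ are the \emph{corners}. There are $2n+2+m(K)$ of them, and exactly two of the $B_i$ meet at each.

\begin{Lem}\label{lem:sheets}
There are $n$ disjoint arcs which cut $\Hh$ into sheets $\Omega_0,\dots,\Omega_n$ with $a_j,e_j\in\pa\Omega_j$, such that
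\[
  z=|\re\sqrt f|+i\,|\im\sqrt f|
\]
maps each sheet conformally or anticonformally onto the interior of $Q$. The arc between $\Omega_{j-1}$ and $\Omega_j$ is mapped onto a compact interval $S_j\subset\pa Q\setminus\{0\}$, which is imaginary for odd $j$ and real for even $j$. Conversely, any such intervals $S_1,\dots,S_n$ occur.
\end{Lem}

\begin{proof}
The function $f$ has degree $n+1$, hence $2n$ critical points. There is one in each $(a_j,a_{j-1})$ and one in each $E_j$, $1\le j\le n$, so there are no others. Therefore $\{\zeta\in\Hh:f(\zeta)\in\R\}$ consists of $n$ disjoint arcs joining the critical points in pairs, and $f$ maps each complementary region conformally onto a half-plane. Each region thus has exactly one zero and one pole on its boundary. This forces the $j$-th arc to join $(a_j,a_{j-1})$ to $E_j$. Along it $f$ is monotone and has the sign $(-1)^j$.

For the converse, glue $n+1$ copies of $Q$ along the $S_j$, with alternating orientations, and uniformize the resulting disc. The function equal to $z^2$ on the even copies and to $\bar z^2$ on the odd ones is holomorphic, and real on the boundary. After an affine change of $\zeta$ it is of the form $f$.
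\end{proof}

The edge $E_0$ is the positive real axis of $\Omega_0$, and we put $S_0=z(K)$. The intervals $S_1,\dots,S_n$ and the components of $S_0$ are the \emph{slits}. Let $\delta$ be the length of the longest slit.

We now construct the horizontal coordinates. For $b=(b_0,\dots,b_n)\in\R^{n+1}$ consider the maps $X=(X_1,X_2)$ which are locally of class $H^1$ away from the ends, satisfy $X_i=0$ on $B_i$, and for which $X-b_jz$ has finite Dirichlet integral on $\Omega_j$ for every $j$. Using $z$ as a coordinate on each sheet, and writing $\nu$ for the inner normal, we define
\begin{equation}\label{eq:energy}
  \cE(X)=\sum_{j=0}^n\Big(\frac12\int_{\Omega_j}|\nabla(X-b_jz)|^2-b_j\int_{\pa\Omega_j}X\cdot\nu\Big).
\end{equation}
Note that $X\cdot\nu$ vanishes off the slits. For fixed $b$ the functional $\cE$ has a unique minimizer $X^b$, which is linear in $b$. Since $\pa_\nu z=\nu$, the Euler--Lagrange equations say that $X^b_i$ is harmonic in $\Hh$, vanishes on $B_i$, and satisfies the Neumann condition on $\R\setminus B_i$. By reflection we have, near $e_j$,
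\begin{equation}\label{eq:expansion}
  X^b_1=\re\Big(b_jz+\frac{\beta_j^1}{z}+O(z^{-3})\Big),\qquad
  X^b_2=\im\Big(b_jz-\frac{\beta_j^2}{z}+O(z^{-3})\Big).
\end{equation}
We put $\beta_j=\frac12(\beta^1_j+\beta^2_j)$ and define the matrix $M$ by $\beta=Mb$. It is symmetric by Green's formula.

If $b\ge0$ and $b\ne0$, then $X_i^b>0$ off $B_i$ by the maximum principle. Hopf's lemma also holds at corners, in a square root of the local coordinate: the first admissible term in the expansion of a positive solution is nonzero, because all later terms change sign. In particular, the off-diagonal entries of $M$ are positive.

With $\xi=X^b-b_jz$, Green's formula on $\Omega_j$ gives $\int_{\pa\Omega_j}(\xi\cdot\nu-z\cdot\pa_\nu\xi)=\pi\beta_j$. We integrate by parts in \eqref{eq:energy}, using $z\cdot\nu=0$ and $\sum_j\int_{\pa\Omega_j}X^b\cdot\pa_\nu X^b=0$, and obtain
\begin{equation}\label{eq:value}
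  \cE(X^b)=-\frac\pi2\langle Mb,b\rangle .
\end{equation}
Let $M'$ be the matrix $M$ without its last row and column, and set
\[
  p=\sup\{\langle Mb,b\rangle:\ b_n=1\}.
\]

\begin{Lem}\label{lem:p}
a) We have $p<\infty$ if and only if $M'$ is negative definite. In that case the supremum is attained at a unique $b$. It satisfies $b_j>0$ and $\beta_j=0$ for $j<n$, and $\beta_n=p$.

b) There is an absolute constant $c>0$ such that $p\ge c\,\delta^2$.

c) There is a configuration with $m(K)=1$ and $p<\infty$.
\end{Lem}

\begin{proof}
a) By Perron--Frobenius the largest eigenvalue of $M'$ has a positive eigenvector $w$. If this eigenvalue is nonnegative, then $\langle Mb,b\rangle\to\infty$ for $b=(sw,1)$ and $s\to\infty$, because $M_{nj}>0$ for $j<n$. Otherwise $(-M')^{-1}$ exists and has positive entries, and the remaining claims follow.

b) Take $b=(1,\dots,1)$ and $X=z+\epsilon\delta\chi\nu$. Here $\nu$ is the normal along the longest slit, and $\chi$ is a standard bump function scaled to the half-disc over that slit, on the one or two sheets containing it. Then $\cE(X)\le C\epsilon^2\delta^2-c\epsilon\delta^2$. Choose $\epsilon$ small and use \eqref{eq:value}.

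c) Let $S_0=[0,\delta]$, and let $S_1,\dots,S_n$ have length $\delta$ and distance $1$ from the origin. Suppose $b_n=0$ and $b\ne0$, and write $\xi=X^b-b_jz$ on $\Omega_j$. The component of $\xi$ normal to a slit vanishes on the boundary next to that slit. So the boundary terms in \eqref{eq:energy} are at most $C\delta|b|\,\|\nabla\xi\|_2$. The component tangent to $S_j$ jumps across $S_j$ by $(b_{j-1}-b_j)|z|$, and on both sheets it vanishes on a fixed segment of the other axis. Hence
\[
  \|\nabla\xi\|_2^2\ge\frac{c}{|\log\delta|}\sum_{j=1}^n(b_j-b_{j-1})^2\ge\frac{c\,|b|^2}{|\log\delta|}.
\]
For small $\delta$ we get $\cE(X^b)>0$, so $M'$ is negative definite.
\end{proof}

The vertical coordinate will be $t=\frac12g_K$, where $g_K$ is the Green function of $\C\setminus K$ with pole at infinity. It vanishes on $B_3$ and satisfies the Neumann condition on $\R\setminus B_3$. Since $|z|^2/|\zeta|\to1$ at $e_n$, we have there
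\[
  t=\log|z|+\gamma+o(1),\qquad 2\gamma=-\log\capa K .
\]
The functional to be minimized is
\[
  \Psi=\log p+2\gamma=\log\frac{p}{\capa K}\in(-\infty,\infty].
\]
It is invariant under translations and dilations of $\zeta$, so we may always assume $\delta=1$. The next lemma is where the vortex Hamiltonian enters. We write $\ell(z)=\frac12\log(1+|z|^2)$ and $\ell_j=\max_{S_j}\ell$, and $|S_j|$ for the length of $S_j$.

\begin{Lem}\label{lem:vortex}
There are constants $c,C>0$, depending only on $n$ and $m$, such that every configuration with $\delta=1$ and $m(K)\le m$ satisfies
\[
  \gamma\ge\frac{\ell_1}{m}+\sum_{j=2}^n\ell_j+c\sum_{j=1}^n\log\frac1{|S_j|}-C .
\]
\end{Lem}

\begin{proof}
Let $t_j$ be the restriction of $t$ to $\Omega_j$, viewed as a function on $Q$ and extended to $\C$ by even reflections. Put $\hat S_j=S_j\cup(-S_j)$. Since $t$ is harmonic across the arcs of Lemma~\ref{lem:sheets}, there are even signed measures $\mu_j$ on $\hat S_j$ with
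\[
  \Delta t_j=2\pi(\mu_j-\mu_{j+1})\quad(j<n),\qquad \Delta t_n=2\pi\mu_n .
\]
They all have mass $1$, because $t_j$ is bounded for $j<n$.

We claim that they are positive. We have $t_0=0$ on $\hat S_0$ and $t_j=t_{j-1}$ on $\hat S_j$. So $\mu_0$ is the balayage of $\mu_1$ onto $\hat S_0$. Likewise $2\mu_j$ is the balayage of $\mu_{j-1}+\mu_{j+1}$ onto $\hat S_j$, where $\mu_{n+1}$ is the unit mass at infinity. The masses $N_j$ of the negative parts therefore satisfy $N_0\le N_1$, $2N_j\le N_{j-1}+N_{j+1}$ and $N_{n+1}=0$. Hence they all vanish.

Let $I(\mu)=-\iint\log|z-w|\,d\mu\,d\mu$. Then $\int t_n\,d\mu_n=\gamma-I(\mu_n)$, and $\int t_{j-1}\,d(\mu_j-\mu_{j-1})=I(\mu_j-\mu_{j-1})$ for $1\le j\le n$. Summing gives
\begin{equation}\label{eq:ham}
  \gamma=I(\mu_n)+\sum_{j=1}^nI(\mu_j-\mu_{j-1}).
\end{equation}
We split the kernel as $-\log|z-w|=k(z-w)-\ell(z-w)$, where
\[
  k(z)=\frac12\log(1+|z|^{-2})=\frac12\int_0^\infty e^{-s|z|^2}\,\frac{1-e^{-s}}{s}\,ds .
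\]
The kernel $k$ is positive and positive definite. If $\|\cdot\|$ denotes the associated norm, then $k$ contributes to \eqref{eq:ham} the amount
\[
  \|\mu_n\|^2+\sum_{j=1}^n\|\mu_j-\mu_{j-1}\|^2\ge c\sum_{j=1}^n\|\mu_j\|^2\ge\frac c2\sum_{j=1}^n\log\frac1{|S_j|}.
\]

With $L_{ij}=\iint\ell(z-w)\,d\mu_i\,d\mu_j$, the rest of \eqref{eq:ham} equals
\[
  (2L_{10}-L_{00}-2L_{11})+\sum_{j=2}^n(2L_{j,j-1}-2L_{jj}).
\]
Adjacent layers lie on perpendicular axes, so $\ell(z-w)\ge\max\{\ell(z),\ell(w)\}$ for $z\in\hat S_j$ and $w\in\hat S_{j-1}$. On the other hand $\ell(z-w)\le\max\{\ell(z),\ell(w)\}+\log2$ always, and $\ell(z-w)\le C$ if $z$ and $w$ lie in the same component of $\hat S_j$. For $j\ge1$ the measure $\mu_j$ has mass $\frac12$ on each of $\pm S_j$. Hence $2L_{jj}\le\ell_j+C$ and $2L_{j,j-1}\ge2\ell_j-C$. So the $j$-th term of the sum is at least $\ell_j-C$.

It remains to estimate the first bracket. Let $c_i$ be the $\mu_0$-masses of the at most $m$ components of $\hat S_0$. Let $\Lambda_i$ be the larger of $\ell_1$ and the maximum of $\ell$ on the $i$-th component. Then
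\begin{align*}
  2L_{10}-L_{00}&\ge2\sum_ic_i\Lambda_i-\sum_{i\ne k}c_ic_k\max\{\Lambda_i,\Lambda_k\}-C\\
  &=\sum_{i,k}c_ic_k\min\{\Lambda_i,\Lambda_k\}+\sum_ic_i^2\Lambda_i-C\ \ge\ \Big(1+\frac1m\Big)\ell_1-C .
\end{align*}
Subtracting $2L_{11}\le\ell_1+C$ completes the proof.
\end{proof}

\begin{Rem}\label{rem:vortex}
If each slit is replaced by a point, then \eqref{eq:ham} becomes a vortex type Hamiltonian with vector valued vorticities. In terms of an orthonormal basis $\mathbf u_0,\dots,\mathbf u_n$, these are $\frac12(\mathbf u_j-\mathbf u_{j-1})$ at the points $\pm S_j$, and $c_i\mathbf u_0$ at the components of $\hat S_0$. Their dilation coefficient is
\[
  \sum_{i\ne k}\Gamma_i\cdot\Gamma_k=1-n-\sum_ic_i^2 .
\]
It is negative for all $m$ as soon as $n\ge1$. This is the non-resonance condition behind Lemma~\ref{lem:vortex}.
\end{Rem}

\section{Existence of a minimizer}\label{sec:minimizer}

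\begin{Prop}\label{prop:min}
The infimum of $\Psi$ over the configurations with $m(K)\le m$ is finite and attained. Every minimizer satisfies $m(K)=m$.
\end{Prop}

\begin{proof}
The infimum is finite by Lemmas~\ref{lem:p} and \ref{lem:vortex}. Take a minimizing sequence with $\delta=1$ and $a_n=0$. By the same lemmas, $p$ and $\capa K$ stay between positive constants. Moreover, along a subsequence, $S_1,\dots,S_n$ converge to compact intervals of positive length, which may contain $0$.

\emph{Step 1: the ends stay apart.} Let $\phi_j$ be the inverse of $f|_{\Omega_j}$. By reflection it extends to a univalent map on the sphere minus the one or two real intervals $S_i^2$ with $i\in\{j,j+1\}$, $1\le i\le n$. The images of the $\phi_j$ are disjoint, and $\phi_n(w)=\pm w+O(1)$ at infinity. Fix a large $R$. The complement of $\phi_n(\{|w|>R\})$ contains $0$ and has diameter at most $4R$. So, along a subsequence, all $\phi_j$ converge locally uniformly, and the limit of $\phi_n$ is univalent.

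The map $\phi_{j-1}$ is the analytic continuation of $\phi_j$ across $S_j^2$, and the length of this interval is bounded below. Hence all the limits are nonconstant, and therefore univalent. It follows that $e_j=\phi_j(\infty)$ has a neighbourhood of fixed size which contains no other end and no $a_i$. Thus the points converge to
\[
  a_n\le\dots\le a_0<e_0<\dots<e_{n-1}.
\]

\emph{Step 2: semicontinuity.} The components of $S_0$ have length at most $1$. So, along a subsequence, each component of $K$ converges either to the point $e_0$ or to a possibly degenerate interval in $[a_0,e_0)$. Let the limit set $K$ be the union of the nondegenerate limit intervals. Finite sets are polar, so its capacity is at least the upper limit of the capacities. In particular $K\ne\emptyset$, and clearly $m(K)\le m$.

The limit data define mixed boundary problems, and hence $M$ and $p$, even if some of the $a_j$ coincide. Delete from each member of the sequence the components of $K$ that tend to $e_0$. This enlarges $B_2$, so it does not increase $p$. After this the solutions $X^b$ converge. Indeed, they are locally bounded away from the ends by the maximum principle, and any limit satisfies the limit boundary conditions except at finitely many points, near which it is bounded. So the matrices $M$ converge. Therefore $p$ of the limit is at most the lower limit of $p$. In particular it is finite, and the proof of Lemma~\ref{lem:p}~a) shows that $M'$ is negative definite.

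\emph{Step 3: the $a_j$ are distinct.} Suppose that $a_j=a_{j-1}=a$ in the limit. Put $F=\sqrt f/(\zeta-a)$, which is bounded near $a$, and $Z=(|\re F|,|\im F|)$. The map $Z$ tends to $0$ at $e_n$. Near $e_i$, $i<n$, it has the form $b_iz(1+O(z^{-2}))$ with $b_i>0$, the bracket being a real power series in $z^{-2}$. So its coefficients in \eqref{eq:expansion} satisfy $\beta_i^1+\beta_i^2=0$.

The component $Z_1$ is subharmonic, vanishes on $B_1$, and stays subharmonic after even reflection across $\{f>0\}$. The same holds for $Z_2$ with the two sets interchanged. By the maximum principle $X^b\ge Z$ componentwise, for $b=(b_0,\dots,b_{n-1},0)$. Hence $(Mb)_i\ge0$ for $i<n$, which contradicts the negativity of $M'$.

So the limit is a configuration, and by Step~2 it is a minimizer.

\emph{Step 4: no neck is lost.} Let a configuration with $p<\infty$ be given. We show that $m(K)$ can be raised by one while $\Psi$ strictly decreases. This implies that $m(K)=m$ for every minimizer. Let $\epsilon>0$ be small. We use two standard facts.
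\begin{itemize}
\item Moving an endpoint of the Dirichlet set of one of the scalar problems by $\epsilon$ changes $M$, respectively $\gamma$, by $O(\epsilon)$. Indeed, the move is realized by a local diffeomorphism with dilatation $O(\epsilon)$.
\item A function which is bounded below by $c$ on an interval of length $\epsilon$, and vanishes on a fixed interval, has Dirichlet integral at least $c'/|\log\epsilon|$.
\end{itemize}

If $a_0\notin K$, we add $[a_0,a_0+\epsilon]$ to $K$. This only moves an endpoint of $B_2$, so $p$ changes by $O(\epsilon)$. Since $t(a_0)>0$, Green's formula gives for the new function $\tilde t$
\[
  \frac\pi2(\gamma-\tilde\gamma)=\int_\Hh|\nabla(t-\tilde t)|^2\ge\frac c{|\log\epsilon|}.
\]

If $a_0\in K$, we remove $[a_0,a_0+\epsilon)$ from $K$. Then $\gamma$ changes by $O(\epsilon)$, and $B_2$ acquires a new interval at a point where $X^b_2>0$. For all $b$ near the maximizer of Lemma~\ref{lem:p}~a), formula \eqref{eq:value} gives
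\[
  \pi\big\langle(M-\tilde M)b,b\big\rangle=\int_\Hh|\nabla(X_2^b-\tilde X_2^b)|^2\ge\frac c{|\log\epsilon|}.
\]
Since $\tilde M\to M$, the new maximizer tends to the old one. Hence $\tilde p\le p-c/|\log\epsilon|$.

In both cases $\Psi$ decreases for small $\epsilon$.
\end{proof}

\section{Proof of the existence theorem}\label{sec:proof}

From now on we fix a minimizer from Proposition~\ref{prop:min}, and we let $b$ be as in Lemma~\ref{lem:p}~a). We define
\[
  X=\frac{X^b}{2\sqrt p},\qquad Y=(X_1,X_2,t):\overline\Hh\setminus\{e_0,\dots,e_n\}\to\R^3 .
\]
Each $Y_i$ is harmonic and vanishes on $B_i$. It is positive elsewhere, and satisfies the Neumann condition on $\R\setminus B_i$.

\begin{Lem}\label{lem:conformal}
The map $Y$ is conformal.
\end{Lem}

\begin{proof}
The Hopf differential $\varphi\,d\zeta^2=\sum_i(\pa_\zeta Y_i)^2d\zeta^2$ is holomorphic in $\Hh$, and real on $\R$ away from the corners. At a corner which is not an end it has at most a simple pole. Near an end, \eqref{eq:expansion} shows that in the coordinate $z$ it equals
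\[
  O(z^{-4})\,dz^2\ \text{ for $j<n$},\qquad
  \Big(\Big(\frac14-\frac{\beta_n}{4p}\Big)z^{-2}+O(z^{-4})\Big)dz^2\ \text{ for $j=n$.}
\]
Here we used $\beta_j=0$ for $j<n$. As $\beta_n=p$, it has at most simple poles at the ends as well. So $\varphi$ is a rational function with at most simple poles, located at the finite corners, and $\varphi=O(\zeta^{-3})$ at infinity.

Let $V$ be a smooth compactly supported vector field on $\overline\Hh$ which is real on $\R$ and constant near each finite corner. Its flow deforms the configuration and preserves $m(K)$. Pulling back by the flow, we may view this as a change $h_\epsilon$ of the metric away from the corners. The coordinate $z$ near $e_j$ changes to $cz(1+O(z^{-2}))$, with $c=1$ for $j=n$. This does not affect $b_j\beta_j$.

Apply Green's formula to the old and the new solutions with the same singular parts. This gives Hadamard's formulas
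\[
  -\frac\pi2\frac d{d\epsilon}\langle Mb,b\rangle=\frac d{d\epsilon}\frac12\int|\nabla X^b|^2_{h_\epsilon}dv_{h_\epsilon},\qquad
  -\frac\pi4\frac{d\gamma}{d\epsilon}=\frac d{d\epsilon}\frac12\int|\nabla t|^2_{h_\epsilon}dv_{h_\epsilon}
\]
at $\epsilon=0$. On the right the functions are kept fixed, and we integrate over the region where the metric changes. Since $b$ is a nondegenerate maximizer, $\frac d{d\epsilon}\langle Mb,b\rangle=\frac{dp}{d\epsilon}$. Hence
\[
  0=-\frac\pi8\frac{d\Psi}{d\epsilon}=\frac d{d\epsilon}\frac12\int|\nabla Y|^2_{h_\epsilon}dv_{h_\epsilon}.
\]
The right-hand side is a nonzero constant times $\re\int_\Hh\varphi\,\pa_{\bar\zeta}V$. By Stokes' theorem this is a nonzero constant times $\sum V\operatorname{Res}\varphi$, summed over the finite corners. The values of $V$ there are arbitrary. So all residues vanish, and $\varphi=0$.
\end{proof}

The next lemma shows that the necks of the middle layer appear in the right order. It uses only the equations $\beta_j=0$.

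\begin{Lem}\label{lem:monotone}
The function $X_1$ is strictly increasing on $E_0$.
\end{Lem}

\begin{proof}
Let $v=X_1^b$, and let $v^*$ be a harmonic conjugate. The function $v$ satisfies the Neumann condition on every $E_i$ with $i$ even, so $v^*$ is constant on each of these edges. By a \emph{descending path} we mean a path in $\overline\Hh$ along which $v^*$ is constant and $v$ strictly decreases, and which stops when it reaches $B_1$. Such a path starts at every point outside $B_1$. Indeed, it can always be continued locally, and it stays away from the ends because $|v+iv^*|\to\infty$ there.

The function $v$ is analytic and nonconstant on $E_0$. So if the lemma fails, there are $\zeta'<\zeta''$ in $E_0$ with $v(\zeta')>v(\zeta'')$. By the maximum principle the set $\{v>v(\zeta'')\}$ contains a curve from $\zeta'$ to an end. A descending path from $\zeta''$ cannot cross this curve. It therefore stops on some $E_j$ with $j$ odd.

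Among all descending paths from an edge $E_i$, $i$ even, to an edge $E_j$, $j$ odd, choose one with $|i-j|$ minimal. Suppose that $|i-j|>1$. Start another descending path on an even edge strictly between $E_i$ and $E_j$, and let it follow the first path if they meet. It stops on an odd edge between $E_i$ and $E_j$, or on $E_j$ itself. This contradicts minimality. So $|i-j|=1$, and the path cuts off a single end $e_k$, where $k=\min\{i,j\}<n$.

Let $D$ be the component of the complement of the path in $\Hh$ which is adjacent to $e_k$. Normalize $v^*$ to vanish on $E_i$, and hence on the path. Choose its sign so that $v+iv^*=b_kz+\beta_k^1/z+O(z^{-3})$ near $e_k$. Then $w=X_2^b-v^*$ is bounded and harmonic in $D$. It equals $X_2^b\ge0$ on $E_i$ and on the path, and it is positive at the endpoint of the path. It satisfies the Neumann condition on $E_j$. Hence $w>0$ in $D$. But
\[
  w=2\beta_k\,\frac{\im z}{|z|^2}+O(|z|^{-3})
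\]
near $e_k$, so Hopf's lemma gives $\beta_k>0$. This contradicts $\beta_k=0$.
\end{proof}

The Green function $g_K$ has no critical point in $\Hh$. It has exactly one in each gap between two components of $K$, and this one is nondegenerate; we call these points \emph{saddles}. Each level set of $t$ consists of finitely many arcs, which we orient from left to right. They start at boundary points where $t$ decreases along $\R$, and stop at boundary points where $t$ increases.

Let $s$ be a harmonic conjugate of $\pm t$, chosen to increase along these arcs, and regard $X$ as complex valued. By Lemma~\ref{lem:conformal} we can write
\begin{equation}\label{eq:gauss}
  X_s=e^{i\vartheta}\cosh\sigma,\qquad X_t=-ie^{i\vartheta}\sinh\sigma ,
\end{equation}
where subscripts now denote derivatives. The function $G=e^{\sigma+i\vartheta}=i(X_t-iX_s)$ is holomorphic in $t+is$. Up to a rotation it is the Gauss map.

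\begin{Lem}\label{lem:angle}
For a suitable branch, $-\frac\pi2<\vartheta<\pi$ in $\Hh$.
\end{Lem}

\begin{proof}
By Hopf's lemma and \eqref{eq:expansion}, $\cosh\sigma$ has the following orders of growth:
\begin{itemize}
\item $|\zeta-a_j|^{-1/2}$ at the points $a_j\notin K$;
\item $|\zeta-e_j|^{-3/2}$ at $e_j$ for $j<n$, and $|\zeta|^{1/2}$ at $e_n$;
\item $|\zeta-\zeta_0|^{-1}$ at a saddle $\zeta_0$.
\end{itemize}
It is bounded at the endpoints of $K$. At all these points $G$ is meromorphic in a square root of the local coordinate. So $\vartheta$ is a bounded harmonic function. Its boundary values jump by $\pm\frac\pi2$ at $a_j\notin K$, by $\pm\frac{3\pi}2$ at $e_j$ for $j<n$, and by $\pm\pi$ at the saddles. They are continuous elsewhere on $\R$.

Hopf's lemma also gives the boundary values modulo $2\pi$. Where a level arc starts, $\vartheta\equiv0$ on $B_1$ and $\vartheta\equiv\frac\pi2$ on $B_2$. Where it stops, $\vartheta\equiv\pi$ on $B_1$ and $\vartheta\equiv-\frac\pi2$ on $B_2$.

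We now follow $\R$ from left to right. To the left of $K$ the size of the jumps shows that, for a suitable branch, $\vartheta$ takes only the values $0$ and $\frac\pi2$. On $K$ we have $\cos\vartheta\ge0$ by Lemma~\ref{lem:monotone}. So along the first component of $K$ the function $\vartheta$ stays in $[-\frac\pi2,\frac\pi2]$, and it arrives at $-\frac\pi2$.

At a saddle $\zeta_0$, conformality and Lemma~\ref{lem:monotone} give $X-X(\zeta_0)\sim c(\zeta-\zeta_0)$ with $c>0$. So $\vartheta$ turns like the direction of the level arcs in the $\zeta$-plane, from $-\frac\pi2$ through $0$ to $\frac\pi2$. The same reasoning applies to the following components and saddles. To the right of $K$ we start with the value $-\frac\pi2$, and the size of the jumps shows that only the values $-\frac\pi2$ and $\pi$ occur. The maximum principle completes the proof.
\end{proof}

\begin{Lem}\label{lem:injective}
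The map $Y$ is injective.
\end{Lem}

\begin{proof}
Consider the functions
\[
  J=\frac{\re(\bar Xe^{i\vartheta})}{\cosh\sigma}=\frac{\pa_s|X|^2}{2\cosh^2\sigma},\qquad
  \psi_\theta=\frac{\cos(\vartheta-\theta)}{\cosh\sigma}.
\]
Up to sign they are the normal components of the rotation about the $x_3$-axis and of the horizontal translations. So they solve the Jacobi equation. The function $J$ vanishes on $B_1\cup B_2$, and it is bounded by the orders of growth listed above. On $K$ we have $X_t=0$, hence $\sigma=0$ and $\vartheta_t=0$. So $J$ and $\psi_\theta$ satisfy the Neumann condition there.

We claim that $J\ge0$. Let $U$ be a component of $\{J<0\}$. Since $X$ takes values in the open first quadrant, $\vartheta\notin[0,\frac\pi2]$ on $U$. By Lemma~\ref{lem:angle} and connectedness, $\vartheta(U)$ lies either in $(-\frac\pi2,0)$ or in $(\frac\pi2,\pi)$. Let $\theta$ be the midpoint of that interval. Then $\psi=\psi_\theta$ is positive on $\overline U$, except at corners and saddles.

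The quotient $q=J/\psi$ solves $\operatorname{div}(\psi^2\nabla q)=0$ in $U$. It vanishes on $\pa U\setminus K$ and satisfies the Neumann condition on $K$. Let $\eta$ be a cut-off function which vanishes near the corners and saddles. Testing with $\eta^2q$ gives
\[
  \int_U\eta^2\psi^2|\nabla q|^2\le4\int_UJ^2|\nabla\eta|^2 .
\]
As $J$ is bounded, logarithmic cut-offs make the right-hand side arbitrarily small. So $q$ is a negative constant on $U$. This contradicts the boundary condition, and the claim follows.

The function $\vartheta$ takes the value $0$ in $\Hh$, and $J>0$ at such a point. By the strong maximum principle $J>0$ in $\Hh$. So $|X|$ increases strictly along every level arc of $t$ in $\Hh$.

Two consecutive arcs of the same level are separated by a subinterval of a gap of $K$, possibly a single point. On such a gap $|X|=X_1$ is strictly increasing by Lemma~\ref{lem:monotone}. Hence $X$ is injective on every level set $\{t=c\}$ with $c>0$. On $\{t=0\}=K$ it is injective by Lemma~\ref{lem:monotone}.
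\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=\frac r2-1$ and $m=g-r+3$, so that $n\ge1$ and $m\ge1$. Take eight copies of the closed disc $\overline\Hh\cup\{\infty\}$, indexed by the group generated by the three coordinate reflections. Glue two copies along $B_i$ whenever their indices differ by the $i$-th reflection. This gives a connected closed Riemann surface, in which every edge belongs to two copies and every corner to four.

By Proposition~\ref{prop:min} the disc has $N=2n+2+m$ corners. The Euler characteristic is therefore $8-4N+2N$, and the genus is
\[
  N-3=2n+m-1=g .
\]
Each $e_j$ gives two points of this surface, so there are $2n+2=r$ punctures.

By Schwarz reflection and Lemma~\ref{lem:conformal}, $Y$ extends to a conformal harmonic map on the punctured surface. It has no branch points: in $\Hh$ we have $dt\ne0$, and on $B_i$, including the corners which are not ends, $dY_i\ne0$ by Hopf's lemma. The extension is injective, because $Y$ is injective and $Y_i>0$ off $B_i$. It is proper by \eqref{eq:expansion}, since all $b_j$ are positive.

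Finally, $t$ has a finite limit at $e_j$ for $j<n$, and it grows like $\log|X|$ at $e_n$. So the $2n$ middle ends are horizontal and planar, and the top and bottom ends are horizontal and catenoidal.
\end{proof}

\end{document}
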